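\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\F}{\mathcal{F}}
\newcommand{\tw}{\textit{tw}}
\newcommand{\ball}{\textit{Ball}}
\newcommand{\clip}{\textit{clip}}

\title{Computing a Shortest Cycle of Length Divisible by $q$\\
in Randomized Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$q$-girth} of a weighted undirected graph is the least weight
of a simple cycle whose number of edges is divisible by $q$. Thomassen
showed in 1988 that, for each fixed $q$, the existence of such a cycle
can be decided in polynomial time. To our knowledge, polynomial-time
algorithms for finding a shortest one were known only for $q\leq 2$. We
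give a randomized polynomial-time algorithm for every fixed $q$ and
arbitrary nonnegative weights. More generally, the algorithm finds a
min-weight subgraph from any family that is definable in counting
monadic second-order logic and has a member in every graph of
sufficiently large treewidth.
\end{abstract}

\section{Introduction}

Let $G$ be an $n$-node simple undirected graph whose nodes and edges
have nonnegative rational weights, written in binary. The \emph{weight}
of a subgraph is the total weight of its nodes and edges. All paths and
cycles are simple, and their \emph{length} is their number of edges. The
\emph{$q$-girth} of $G$ is the least weight of a cycle whose length is
divisible by $q$. For instance, with unit edge weights and zero node
weights, $K_{3,3}$ has $2$-girth four and $3$-girth six.

The case $q=1$ is the classical girth problem, studied by Itai and
Rodeh~\cite{IR}. Chang and Lu~\cite{CL} solved it in linear time for
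unweighted planar graphs. For $q=2$ and unweighted graphs,
Monien~\cite{Monien} gave a nearly quadratic algorithm, and Yuster and
Zwick~\cite{YZ} gave a quadratic one. For general $q$,
Thomassen~\cite{Thomassen} proved that every graph of sufficiently large
treewidth has a cycle of length divisible by $q$. Existence is therefore
decidable in polynomial time: either the treewidth is large and the
answer is yes, or dynamic programming applies. This argument does not
locate a \emph{shortest} cycle when the treewidth is large. We know of
no earlier polynomial-time algorithm for the $q$-girth for any
$q\geq 3$, even for unweighted graphs. We handle all $q$.

\begin{theorem}
\label{thm:cycle}
For each fixed positive integer $q$, the $q$-girth of an $n$-node
weighted undirected graph, and a cycle attaining it if there is one, can
be computed in polynomial time with error probability at most $2^{-n}$.
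\end{theorem}

Our proof uses only two properties of these cycles. A family $\F$ of
graphs is \emph{definable} if it consists of the graphs satisfying a
sentence of counting monadic second-order logic. Such a sentence may
quantify over nodes, edges, node sets, and edge sets, and may test the
size of a set modulo a constant. The family is \emph{unavoidable} if,
for some integer $h$, every graph of treewidth at least $h$ has a
subgraph in $\F$.

\begin{theorem}
\label{thm:general}
Let $\F$ be a fixed definable and unavoidable family. There is a
polynomial-time algorithm that, given an $n$-node weighted undirected
graph, finds a min-weight subgraph belonging to $\F$ or reports that no
subgraph belongs to $\F$, with error probability at most $2^{-n}$.
\end{theorem}

By Lemma~\ref{lem:thomassen}, Theorem~\ref{thm:general} also finds, for
fixed $p$ and $q$, a min-weight collection of $p$ node-disjoint cycles
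whose lengths are all divisible by $q$. Likewise, for a fixed planar
graph $H$ of maximum degree at most three, it finds a min-weight
\emph{$q$-divisible subdivision} of $H$, i.e., one in which every edge
of $H$ becomes a path of length divisible by $q$.

\emph{Related work.} Arkin, Papadimitriou, and Yannakakis~\cite{APY}
studied decision problems on lengths modulo $q$, and
Amarilli~\cite{Amarilli} surveys the area. Bj\"orklund, Husfeldt, and
Kaski~\cite{BHK} found shortest even cycles in directed graphs in
randomized polynomial time. Iwata and Yamaguchi~\cite{IY} found shortest
\emph{non-zero} cycles in group-labeled graphs.

The closest result to Theorem~\ref{thm:general} is due to Bentert et
al.~\cite{Bentert}, who find $p$ disjoint cycles of minimum total
weight, without divisibility constraints, in deterministic $n^{O(p^6)}$
time. Like us, they exploit the absence of a light solution. They show
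that it leaves only polynomially many light paths, which can then be
enumerated. This fails under divisibility constraints. For instance, a
chain of $4$-cycles glued at opposite nodes has exponentially many
shortest paths between its ends and no cycle of length divisible by
three.

\emph{Overview.} We follow the plan that Chang and Lu~\cite{CL},
building on Weimann and Yuster~\cite{WY}, use for planar girth. They use
a bound on the optimum to slice the graph into narrow layers without
losing an optimal cycle. They then dissect the result into pieces with
small borders and run a dynamic program over the dissection. Both the
bound and the narrowness of the layers come from planarity.

We replace planarity by the following observation: every subgraph that
is lighter than the optimum has treewidth less than $h$. From this alone
we construct a random node set whose removal leaves a graph of constant
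treewidth. With inverse-polynomial probability, the set contains only
$O(1)$ nodes of a fixed optimal solution. We guess these nodes, put them
back, and apply dynamic programming.

The node set is produced by a sequence of random slicing steps, called
sweeps. Each sweep charges the nodes that it puts at risk, and our bound
on the success probability is exponentially small in the largest total
charge of a node (see Lemma~\ref{lem:survive}). The main difficulty is
to keep this charge within $O(\log n)$, although there are
$\Theta(\log n)$ rounds and one round may cost $\Theta(\log n)$. We show
that every expensive round is followed, within $h+1$ rounds, by a
matching drop in the size of the piece (see Lemma~\ref{lem:charge}).

Several ingredients are adapted from earlier work. Bansal, Reichman, and
Umboh~\cite{BRU} interleave deletions with small separators to reduce
treewidth. They lose a factor $O(\log n\log\log n)$, which would be too
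large for our exponent. Fomin et al.~\cite{FLMPPS} sample low-treewidth
subgraphs that cover an unknown pattern in apex-minor-free graphs, and
they also obtain separators from min-cost flow duality. Ball carving
with exponentially distributed radii goes back to Linial and
Saks~\cite{LS} and Bartal~\cite{Bartal}. Our argument on nested layers
is modeled on that of Klein, Plotkin, and Rao~\cite{KPR}. Splitting a
tree into cells to find a balanced separator is an idea of
Reed~\cite{Reed}, and the recursion that keeps borders bounded is that
of Robertson and Seymour~\cite{RS13}.

Section~\ref{sec:prelim} reduces both theorems to a main lemma.
Section~\ref{sec:framework} introduces sweeps and divides the proof of
the main lemma into three tasks. Sections~\ref{sec:task1},
\ref{sec:task2}, and~\ref{sec:task3} carry out these tasks.
Section~\ref{sec:conclude} lists what remains open.

\section{Preliminaries}
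\label{sec:prelim}

We write $\log$ for the binary logarithm, $\tw(G)$ for the treewidth of
$G$, and $G[U]$ for the subgraph induced by a node set $U$. For a
function $f$ on nodes, $f(U)$ is the sum of $f$ over $U$. The same
notation applies to the nodes of a path or a tree. Let
$\clip(x)=\min\{1,\max\{0,x\}\}$, with $\clip(\infty)=1$.

\subsection{Large treewidth and small treewidth}

We use three known results. The first is stated in~\cite{Thomassen} for
walls. Every planar graph of maximum degree at most three has a
subdivision in a sufficiently large wall.

\begin{lemma}[{Thomassen~\cite[Proposition~3.2]{Thomassen}, with the
grid theorem~\cite{RS5}}]
\label{lem:thomassen}
For each positive integer $q$ and each planar graph $H$ of maximum
degree at most three, there is an integer $h$ such that every graph of
treewidth at least $h$ contains a $q$-divisible subdivision of $H$.
\end{lemma}

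\begin{lemma}[Bodlaender~\cite{Bodlaender}; Borie, Parker, and
Tovey~\cite{BPT}; Courcelle and Mosbah~\cite{CM}]
\label{lem:dp}
Fix an integer $t$ and a definable family $\F$. Given a weighted graph
$G$, it takes polynomial time to decide whether $\tw(G)\leq t$ and, if
so, to find a min-weight subgraph of $G$ in $\F$ or report that there is
none.
\end{lemma}

\begin{lemma}[Robertson and Seymour~\cite{RS2}]
\label{lem:sep}
If $\tw(G)<h$ and $Y\subseteq V(G)$, then there is a set $Z$ of at most
$h$ nodes such that each component of $G-Z$ contains at most $|Y|/2$
nodes of $Y$.
\end{lemma}

\subsection{Proving the theorems by the main lemma}

\begin{definition}
A graph $G$ with nonnegative node weights $w$ is \emph{$h$-thin} if
$\tw(G[U])<h$ holds for every node set $U$ with $w(U)\leq 1$.
\end{definition}

\begin{lemma}
\label{lem:main}
For each fixed $h\geq 3$, there are a constant $c$ and a randomized
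polynomial-time algorithm that, given an $h$-thin graph $G$ with
$n\geq 2$ nodes, outputs a node set $D$ such that
\begin{enumerate}
\item $\tw(G-D)\leq 16h+11$, and
\item for each node set $S$ with $w(S)\leq 2$, we have
$\Pr[\,|S\cap D|\leq c\,]\geq n^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $h\geq 3$ witness that $\F$ is unavoidable. Let the input graph
$G_0$ have $n\geq 2$ nodes and $m$ edges. The algorithm applies
Lemma~\ref{lem:dp} to polynomially many subgraphs of $G_0$ and returns
the lightest member of $\F$ that it finds, if any. It is therefore
correct when no subgraph of $G_0$ belongs to $\F$. Otherwise, let $K^*$
be an optimal subgraph and let $g$ be its weight.

\emph{Stage 1: Handling $g=0$.} Delete all nodes and edges of positive
weight. Then delete edges one at a time until the treewidth is at most
$h$, and apply Lemma~\ref{lem:dp}. Deleting an edge lowers the treewidth
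by at most one. Hence the resulting graph either is the whole
zero-weight subgraph or has treewidth exactly $h$. If $g=0$, it contains
a member of $\F$ in both cases. From now on assume $g>0$.

\emph{Stage 2: Obtaining a thin graph.} If $\omega$ is the largest
weight of a node or edge of $K^*$, then $\omega\leq g\leq(n+m)\omega$.
Thus $\tau<g\leq 2\tau$ holds for some $\tau=2^j\omega$ with an integer
$j$ between $-1$ and $\log(n+m)$. We try all choices of $\omega$ and
$j$, abandoning any run of Lemma~\ref{lem:main} that gets stuck or
exceeds its time bound. Consider the correct choice, and divide all
weights by $\tau$, so that $1<g\leq 2$.

Let $G$ be obtained from $G_0$ by subdividing each edge once and moving
the weight of the edge to the new node. For $U\subseteq V(G)$, let
$K(U)$ be the subgraph of $G_0$ formed by the original nodes in $U$ and
the edges whose new node and two ends all lie in $U$. If $w(U)\leq 1$,
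then $K(U)$ has no subgraph in $\F$, so $\tw(K(U))<h$. The graph $G[U]$
arises from $K(U)$ by subdividing edges and adding nodes of degree at
most one. Hence $\tw(G[U])\leq\max\{\tw(K(U)),2\}<h$, and $G$ is
$h$-thin.

\emph{Stage 3: Sampling.} Compute $D$ by Lemma~\ref{lem:main}. For each
$Y\subseteq D$ with $|Y|\leq c$, let $U=(V(G)\setminus D)\cup Y$ and
apply Lemma~\ref{lem:dp} to $K(U)$. This graph is a minor of $G[U]$, so
its treewidth is at most $16h+11+c$. Let $S$ consist of the nodes of $G$
that represent the nodes and edges of $K^*$. We have $w(S)\leq 2$. If
$|S\cap D|\leq c$, then $K(U)$ contains $K^*$ for $Y=S\cap D$. Repeating
this stage $\lceil n\,|V(G)|^c\rceil$ times makes the error probability
at most $e^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
The cycles of length divisible by $q$ are the nonempty connected
$2$-regular graphs whose number of edges is $0$ modulo $q$. They form a
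definable family, which is unavoidable by Lemma~\ref{lem:thomassen} with
$H=K_3$. Apply Theorem~\ref{thm:general}.
\end{proof}

The remaining sections establish Lemma~\ref{lem:main}.

\section{Framework: sweeps, dissection processes, and charges}
\label{sec:framework}

From now on $G$ is an $h$-thin graph with at most $n$ nodes, and hidden
constants depend only on $h$. Define
\[
k=15h+12,\qquad \rho=\frac{1}{72(h+1)3^k},\qquad L=4h(h+1)k^{h+1}.
\]
A node is \emph{heavy} if its weight exceeds $\rho/(16(h+1))$. We assume
that $G$ has no heavy nodes until the proof of Lemma~\ref{lem:main} at
the end of Section~\ref{sec:task3}.

\begin{definition}
Suppose that each node $v$ of a set $U$ is assigned numbers
$0\leq\alpha(v)\leq\beta(v)\leq\gamma(v)\leq 1$. At a \emph{threshold}
$\theta\in(0,1)$, node $v$ is
\[
\begin{array}{ll@{\qquad}ll}
\textit{high}&\text{if }\theta<\alpha(v),&
\textit{cut}&\text{if }\alpha(v)\leq\theta<\beta(v),\\
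\textit{middle}&\text{if }\beta(v)\leq\theta<\gamma(v),&
\textit{low}&\text{if }\gamma(v)\leq\theta.
\end{array}
\]
The assignment is a \emph{sweep} of $U$ if it has the following
properties.
\begin{itemize}
\item \emph{Property 1:} $\beta(v)-\alpha(v)\leq w(v)/\rho$ for each
$v\in U$.
\item \emph{Property 2:} At each threshold, at most $h$ nodes are
middle.
\item \emph{Property 3:} $\alpha(v)\leq\gamma(u)$ for each ordered pair
of adjacent nodes $u,v\in U$.
\end{itemize}
\end{definition}

By Property~3, no low node is adjacent to a high node. The restriction
of a sweep to a subset is again a sweep. Cut nodes will be deleted from
the graph, whereas middle nodes will stay and serve as separators.

A \emph{dissection process} maintains a collection of disjoint node
sets, called \emph{pieces}. It starts with one piece and performs steps
of two kinds, each chosen according to the earlier outcomes.
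\begin{itemize}
\item A \emph{free step} replaces a piece by disjoint subsets of it. The
nodes left out are \emph{retired}.
\item A \emph{sweep step} chooses a piece $U$, a sweep of $U$, and an
integer \emph{rate} $\lambda\geq 1$. It then draws a threshold
$\theta\in(0,1)$ with density
$\lambda e^{-\lambda\theta}/(1-e^{-\lambda})$. It deletes the cut nodes,
retires the middle nodes, and replaces $U$ by the set of low nodes and
the set of high nodes.
\end{itemize}
A sweep step \emph{charges} $4e^{-\lambda/2}$ to every node of $U$, and
an additional $\lambda$ to every node of $U$ that is not high. For
instance, a step of rate one charges each node at most five. A process
is \emph{efficient} if it runs in polynomial time and, in every run,
each rate and the total charge of each node are $O(\log n)$.

\begin{definition}
An \emph{$r$-ranking} of a graph assigns to each node a rank in
$\{1,\ldots,r\}$ such that each nonempty connected subgraph has a unique
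node of smallest rank.
\end{definition}

We prove Lemma~\ref{lem:main} by completing three tasks.
\begin{itemize}
\item \emph{Task 1.} Computing a sweep that separates given trees.
\item \emph{Task 2.} Designing an efficient process whose undeleted
nodes have an $O(\log n)$-ranking.
\item \emph{Task 3.} Designing an efficient process that, given such a
ranking, leaves a graph of constant treewidth.
\end{itemize}
The next lemma explains why efficiency suffices.

\begin{lemma}
\label{lem:survive}
Let $w(S)\leq 2$. With probability $n^{-O(1)}$, an efficient process
deletes at most $512/\rho^2$ nodes of $S$.
\end{lemma}

\begin{proof}
Consider a sweep step on a piece $U$ at rate $\lambda$. For
$v\in S\cap U$, let $J(v)=[\alpha(v),\beta(v))$, and let $C$ be the
union of these intervals. Let $\mu(\theta)$ be the measure of
$C\cap[0,\theta]$, and let $x=\mu(1)$. The step is \emph{narrow} if
$x\leq 1/2$ and \emph{wide} otherwise. We define when the step
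\emph{succeeds}, and a \emph{cost} for it, such that, conditioned on all
earlier outcomes,
\begin{equation}
\label{eq:step}
\mathbb{E}\bigl[\mathbf{1}_{\text{success}}\cdot
e^{\text{cost}}\bigr]\geq 1.
\end{equation}

\emph{Narrow steps.} The step succeeds if $\theta\notin C$, i.e., if no
node of $S$ is cut. Its cost is $\lambda\mu(\theta)+4xe^{-\lambda/2}$.
Since $\theta-\mu(\theta)$ is the measure of $[0,\theta]\setminus C$,
\[
\mathbb{E}\bigl[\mathbf{1}_{\theta\notin C}\,e^{\lambda\mu(\theta)}\bigr]
=\frac{\int_0^{1-x}\lambda e^{-\lambda t}\,dt}{1-e^{-\lambda}}
=1-\frac{e^{\lambda x}-1}{e^{\lambda}-1}
\geq 1-\frac{2x}{e^{\lambda/2}+1}
\geq\exp\bigl(-4xe^{-\lambda/2}\bigr).
\]
The first inequality uses $e^{\lambda x}-1\leq 2x(e^{\lambda/2}-1)$,
which holds by convexity. The second uses $1-z\geq e^{-2z}$ for
$0\leq z\leq 1/2$. This gives~\eqref{eq:step}. The interval of a high
node does not meet $[0,\theta]$. By Property~1, the cost is therefore at
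most the sum, over $v\in S\cap U$, of $w(v)/\rho$ times the charge of
$v$ in this step. By efficiency and $w(S)\leq 2$, the narrow steps of
any run have total cost $O(\log n)$.

\emph{Wide steps.} The step succeeds if $1/8\leq\mu(\theta)\leq x-1/8$
and at most $16/\rho$ nodes of $S$ are cut. Its cost is $\lambda+3$.
Since $\mu$ is $1$-Lipschitz, the first condition holds on a set of
measure at least $1/4$. The lengths of the intervals $J(v)$ sum to at
most $2/\rho$, so the second condition fails on a set of measure at most
$1/8$. The density of $\theta$ is at least $e^{-\lambda}$. Hence the
step succeeds with probability at least $e^{-\lambda}/8$, which
gives~\eqref{eq:step}.

We next bound the number of successful wide steps. Call a piece
\emph{rich} if its nodes in $S$ have total weight at least $\rho/16$. We
claim that a successful wide step creates two rich pieces. There are no
heavy nodes, so each $J(v)$ has length at most $\delta=1/(16(h+1))$. The
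intervals of cut nodes contain $\theta$, so together they cover measure
at most $\delta$ on each side of $\theta$. The intervals of middle nodes
cover measure at most $h\delta$. Thus the intervals of low nodes cover
measure at least $1/8-(h+1)\delta=1/16$ of $[0,\theta]$. Likewise, those
of high nodes cover measure at least $1/16$ of $[\theta,1]$. The claim
follows from Property~1.

The pieces of a run form a rooted tree, in which the children of a piece
are the pieces that replace it. The rich pieces, if any, form a subtree
containing the root. The leaves of this subtree are disjoint sets, so
there are at most $32/\rho$ of them. Each successful wide step gives a
vertex of this subtree with two children. Hence a run has at most
$32/\rho$ successful wide steps.

It follows that a run in which all sweep steps succeed deletes at most
$(32/\rho)(16/\rho)$ nodes of $S$ and has total cost $O(\log n)$. Let
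$\Pi$ be the product of $\mathbf{1}_{\text{success}}\cdot
e^{\text{cost}}$ over all sweep steps. The number of steps is bounded,
so applying~\eqref{eq:step} step by step yields
\[
1\leq\mathbb{E}[\Pi]\leq
\Pr[\text{all sweep steps succeed}]\cdot e^{O(\log n)}.\qedhere
\]
\end{proof}

Our processes use a threshold only by comparing it with $O(n)$ rational
numbers that are known before it is drawn. It therefore suffices to
sample one of the $O(n)$ intervals between these numbers. With fair
coins, this can be done in polynomial time so accurately that the
distribution of the whole run changes, in total variation, by at most
half of the probability bound in Lemma~\ref{lem:survive}. We thus treat
the thresholds as exact.

\section{Task 1: computing a separating sweep}
\label{sec:task1}

The weight of a path includes the weights of both ends. A rooted tree in
$G$ is \emph{shallow} if each of its paths starting at the root has
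weight at most $3\rho$. In particular, a single node is a shallow tree.

\begin{lemma}
\label{lem:flow}
Given a node set $U$ and $k$ node-disjoint shallow trees in $G[U]$ with
root set $X$, it takes polynomial time to compute a sweep of $U$ such
that the following statements hold at every threshold.
\begin{enumerate}
\item No node of $X$ is cut. At least $4h+4$ nodes of $X$ are not low,
and at least $4h+4$ nodes of $X$ are not high.
\item One of the trees has only low nodes, and another has only high
nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell(v)=0$ for $v\in X$ and $\ell(v)=w(v)/(36\rho)$ for
$v\in U\setminus X$. For disjoint sets $A,B\subseteq X$ with
$|A|=|B|=4h+4$, consider the linear program
\[
\text{maximize }\sum_P (1-\ell(P))f_P
\quad\text{subject to}\quad f\geq 0
\quad\text{and}\quad\sum_{P\ni v}f_P\leq 1\ \text{ for all }v\in U,
\]
where $P$ ranges over the paths of $G[U]$ from $A$ to $B$. This is a
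min-cost flow problem with unit node capacities. In polynomial time we
obtain an integral optimum and a dual optimum. The former is a family
$\mathcal{P}(A,B)$ of node-disjoint paths, each with $\ell(P)\leq 1$.
The latter is a function $y\geq 0$ on $U$ with $y(P)+\ell(P)\geq 1$ for
every path $P$ from $A$ to $B$.

We first show that $|\mathcal{P}(A,B)|\leq h$ for some pair $(A,B)$.
Suppose not. Choose $h+1$ paths from $\mathcal{P}(A,B)$ for each of the
at most $3^k$ pairs, and let $W$ consist of $X$ and the nodes of the
chosen paths. We have
\[
w(W)\leq k\rho+3^k(h+1)\cdot 36\rho\leq 1.
\]
By thinness and Lemma~\ref{lem:sep}, there is a set $Z$ of at most $h$
nodes such that each component of $G[W]-Z$ has at most $k/2$ nodes of
$X$. Collect components in nonincreasing order of their number of nodes
in $X$, until they contain at least $k/3$ such nodes. They then contain
at most $2k/3$ such nodes, and the other components contain at least
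$k/3-h=4h+4$. Choose $A$ in the collected components and $B$ in the
others. The $h+1$ disjoint paths chosen for $(A,B)$ all meet $Z$, a
contradiction.

Fix a pair with $|\mathcal{P}(A,B)|\leq h$, and let $y$ be its dual
optimum. By complementary slackness, $y$ vanishes outside the paths of
$\mathcal{P}(A,B)$, and each of these paths has $y(P)+\ell(P)=1$. In
particular, $y(U)\leq h$. Let $\gamma'(v)$ be the minimum of
$y(P)+\ell(P)$ over the paths $P$ of $G[U]$ from $A$ to $v$, or $\infty$
if there is none. Let
\[
\beta'(v)=\gamma'(v)-y(v),\qquad \alpha'(v)=\beta'(v)-\ell(v).
\]
Obtain $\alpha,\beta,\gamma$ from $\alpha',\beta',\gamma'$ by applying
$x\mapsto\clip(3x-1)$. The status of a node at threshold $\theta$ equals
its status with respect to $\alpha',\beta',\gamma'$ at
$\theta'=(1+\theta)/3\in(1/3,2/3)$.

Property~1 holds because $\beta(v)-\alpha(v)\leq 3\ell(v)$. For adjacent
nodes $u$ and $v$ we have $\gamma'(v)\leq\gamma'(u)+y(v)+\ell(v)$, which
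gives Property~3. Each path of $\mathcal{P}(A,B)$ minimizes $y+\ell$
among the paths from $A$ to $B$, so each of its prefixes attains
$\gamma'$ at its last node. Hence the intervals
$[\alpha'(v),\gamma'(v))$ of its nodes are disjoint, and the path has at
most one middle node. A middle node $v$ has $y(v)>0$ and thus lies on
one of these paths. Property~2 follows.

Nodes of $X$ have $\alpha'=\beta'$, nodes of $A$ have $\alpha'=0$, and
nodes of $B$ have $\gamma'\geq 1$. This proves Statement~1.

The $4h+4$ trees rooted in $A$ are disjoint, so one of them, $T$, has
$y(T)\leq 1/4$. Each path $P$ of $T$ from its root satisfies
$y(P)+\ell(P)\leq 1/4+1/12=1/3$. Hence $\gamma'\leq 1/3$ on $T$, and all
nodes of $T$ are low. Likewise, some tree $T'$ with root $b\in B$ has
$y(T')\leq 1/4$. For $v\in V(T')$, going from $A$ to $v$ and then along
$T'$ to $b$ shows $1\leq\gamma'(b)\leq\alpha'(v)+1/3$. Hence
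$\alpha'(v)\geq 2/3$, and all nodes of $T'$ are high. This proves
Statement~2.
\end{proof}

\section{Task 2: obtaining a logarithmic ranking}
\label{sec:task2}

\begin{lemma}
\label{lem:rank}
There is an efficient process, starting from the piece $V(G)$, that
deletes a set $D_1$ and computes an $O(\log n)$-ranking of $G-D_1$.
\end{lemma}

Let $d_U(u,v)$ be the least weight of a path between $u$ and $v$ in
$G[U]$, or $\infty$ if there is none. A \emph{ball of radius $r$ in $U$}
is a set $\ball_U(u,r)=\{v\in U: d_U(u,v)\leq r\}$ with $u\in U$. A
shortest-path tree of a ball of radius at most $3\rho$, rooted at its
center, is shallow. Section~\ref{sub:balls} shows how to break up large
balls. Section~\ref{sub:process} describes the process, and
Section~\ref{sub:charges} bounds its charges.

\subsection{Breaking up large balls}
\label{sub:balls}

\begin{lemma}
\label{lem:fan}
Let $T_0,\ldots,T_h$ be shallow trees, and let $s\geq 1$. Let
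$A_0,\ldots,A_h$ be pairwise disjoint sets, where $A_i$ is the node set
of a subtree of $T_i$ containing its root. If each component of each
$T_i-A_i$ has at most $s$ nodes, then at most $2h(h+1)s$ nodes belong to
all of the trees.
\end{lemma}

\begin{proof}
Suppose that there are more common nodes. Greedily choose a set $Y$ of
$2h+1$ of them, no two in the same component of any $T_i-A_i$. This is
possible because each choice excludes at most $(h+1)s$ nodes, itself
included. Let $W$ consist of the nodes on the paths from the root to $Y$
in all $h+1$ trees. We have $w(W)\leq(h+1)(2h+1)\cdot 3\rho\leq 1$. By
thinness and Lemma~\ref{lem:sep}, there is a set $Z$ of at most $h$
nodes such that each component of $G[W]-Z$ has at most $h$ nodes of $Y$.

Some $A_i$ is disjoint from $Z$. The $2h+1$ paths of $T_i$ from its root
to $Y$ are disjoint outside $A_i$, so at least $h+1$ of them avoid $Z$.
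They share the root, so one component of $G[W]-Z$ has $h+1$ nodes of
$Y$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:progress}
Given a set $U$ of $N\geq L$ nodes, it takes polynomial time to find
either
\begin{enumerate}[(i)]
\item $k$ node-disjoint shallow trees in $G[U]$, each with at least
$N/L$ nodes, or
\item a set $Z\subseteq U$ of at most $L$ nodes such that each ball of
radius $3\rho$ in $U\setminus Z$ has at most $(1-1/L)N$ nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Z=\varnothing$ and perform up to $h+1$ iterations of the
following. If $Z$ satisfies~(ii), stop. Otherwise take a shallow tree in
$G[U\setminus Z]$ with more than $(1-1/L)N$ nodes. As long as possible,
choose a deepest node whose remaining subtree has at least $N/L$ nodes,
and detach that subtree. The detached subtrees, and the final remainder
if it is nonempty, are the \emph{cells} of this iteration. Each cell is
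a shallow tree, and removing its root leaves components with fewer than
$N/L$ nodes. If at least $k$ subtrees were detached, stop with~(i).
Otherwise add the at most $k$ roots of the cells to $Z$. Throughout,
$|Z|\leq k(h+1)\leq L$.

Suppose that all $h+1$ iterations end without stopping. More than
$N-(h+1)N/L\geq N/2$ nodes lie in all $h+1$ trees. We can therefore
select one cell from each iteration such that the selected cells have
more than
\[
\frac{N}{2k^{h+1}}=2h(h+1)\frac{N}{L}
\]
nodes in common. Their roots are distinct, since a node of $Z$ occurs in
no later tree. This contradicts Lemma~\ref{lem:fan}, applied with
$s=N/L$ and with each $A_i$ consisting of a root.
\end{proof}

\subsection{The process}
\label{sub:process}

For a node set $R$, a node $z\in R$, and a number $r$, let
$\sigma(R,z,r)$ be the assignment
\[
\alpha(v)=\clip\Bigl(\frac{d_R(z,v)-w(v)-r}{\rho}\Bigr),\qquad
\beta(v)=\gamma(v)=\clip\Bigl(\frac{d_R(z,v)-r}{\rho}\Bigr).
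\]
This is a sweep of $R$. Indeed, Property~1 is immediate, there are no
middle nodes, and $d_R(z,v)-w(v)\leq d_R(z,u)$ holds for adjacent $u$
and $v$. At threshold $\theta$, the low nodes form
$\ball_R(z,r+\theta\rho)$, and $v$ is high if and only if
$d_R(z,v)-w(v)>r+\theta\rho$.

The process works in \emph{rounds}. The only piece of the first round is
$V(G)$. Let $U$ be a piece of the current round and let $N=|U|$. If
$N<L$, we retire all of $U$. Otherwise we run the following steps.
\begin{enumerate}[\em Step 1.]
\item Apply Lemma~\ref{lem:progress} to $U$. In case~(i), sweep $U$ at
rate one, using the sweep that Lemma~\ref{lem:flow} gives for the $k$
trees. In case~(ii), retire $Z$.
\item For each of the at most two resulting pieces $R$, repeat the
following until $R$ is empty.
\begin{enumerate}[(a)]
\item Choose $z\in R$ maximizing $s=|\ball_R(z,2\rho)|$.
\item Sweep $R$ using $\sigma(R,z,2\rho)$ at rate
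$1+\lceil 2\log(N/s)\rceil$. Let $Q$ and $R'$ be the sets of low and
high nodes, respectively.
\item Sweep $Q$ at rate one, using the restriction of
$\sigma(R,z,\rho)$. The low nodes form the \emph{inner layer} and the
high nodes form the \emph{outer layer}. Each nonempty layer becomes a
piece of the next round. Continue with $R=R'$.
\end{enumerate}
\end{enumerate}

After Step~1, each ball of radius $3\rho$ in a resulting piece has at
most $(1-1/L)N$ nodes. In case~(i), this is because each of the two
pieces misses one of the $k$ trees, by Lemma~\ref{lem:flow}(2). In
Step~2 we have
\begin{equation}
\label{eq:sandwich}
z\in\ball_R(z,2\rho)\subseteq Q\subseteq\ball_R(z,3\rho).
\end{equation}
Since balls only shrink when $R$ shrinks, each layer has at most
$(1-1/L)N$ nodes. Hence there are $O(\log n)$ rounds. Each round has at
most $n$ iterations of Step~2, so the process takes polynomial time. All
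rates are $O(\log n)$.

\subsection{Bounding the charges}
\label{sub:charges}

\begin{lemma}
\label{lem:charge}
In every run of the above process, each node has total charge
$O(\log n)$.
\end{lemma}

\begin{proof}
Fix a run and a node $v$. Let $U_1\supseteq\cdots\supseteq U_t$ be the
pieces that contain $v$ at the beginnings of the rounds, and let
$N_i=|U_i|$. We have $t=O(\log n)$. For each $i<t$, there is exactly one
iteration of Step~2 in round $i$ with $v\in Q$. Denote the values of
$R,z,s,Q$ in that iteration by $R_i,z_i,s_i,Q_i$.

Consider round $i$. Steps~1 and~2(c) together charge $v$ at most ten.
By~\eqref{eq:sandwich}, each iteration of Step~2 removes at least $s$
nodes from $R$, so the values of $s$ for $U_i$ sum to at most $N_i$. The
rate $\lambda$ of Step~2(b) satisfies $e^{-\lambda/2}\leq s/N_i$. Hence
the charges of the form $4e^{-\lambda/2}$ in Step~2(b) sum to at most
four. The additional charge $\lambda$ of Step~2(b) is applied to $v$ at
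most once in the round, because $v$ then leaves $R$. It is at most
$2+2\log(N_i/s_i)$ for $i<t$, and at most $2+2\log n$ for $i=t$. The
total charge of $v$ is therefore at most
\begin{equation}
\label{eq:total}
O(\log n)+2\sum_{i<t}\log(N_i/s_i).
\end{equation}

We claim that
\begin{equation}
\label{eq:drop}
N_{i+h+1}\leq 2h(h+1)s_i\qquad\text{whenever }i+h+1\leq t.
\end{equation}
Let $j$ range over $i,\ldots,i+h$. By $R_j\subseteq R_i$ and the choice
of $z_i$, each ball of radius $2\rho$ in $R_j$ has at most $s_i$ nodes.
If some $U_{j+1}$ is an inner layer, then it lies in such a ball,
and~\eqref{eq:drop} holds. Assume that each $U_{j+1}$ is an outer layer.

Let $T_j$ be a shortest-path tree of the ball $Q_j$, rooted at $z_j$. It
is shallow. Write $d(u)=d_{R_j}(z_j,u)$, let $\theta$ be the threshold
of the corresponding Step~2(c), and define
\[
A_j=Q_j\setminus U_{j+1}=\{u\in Q_j: d(u)-w(u)\leq(1+\theta)\rho\}.
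\]
The value $d(u)-w(u)$ is zero at the root. At any other node, it equals
the value of $d$ at the parent. It is thus nondecreasing along paths
from the root, and $A_j$ spans a subtree of $T_j$ containing the root.

Let $u$ be the top node of a component of $T_j-A_j$, and let $x$ be any
node of this component. The tree path from $u$ to $x$ has weight
\[
d(x)-\bigl(d(u)-w(u)\bigr)\leq 3\rho-\rho=2\rho.
\]
Hence the component lies in $\ball_{R_j}(u,2\rho)$ and has at most $s_i$
nodes. The sets $A_j$ are pairwise disjoint, since
$A_j\subseteq U_j\setminus U_{j+1}$. All $h+1$ trees $T_j$ contain
$U_{i+h+1}$. Lemma~\ref{lem:fan} now gives~\eqref{eq:drop}.

By~\eqref{eq:drop}, the terms of the sum in~\eqref{eq:total} with
$i\leq t-h-1$ add up to at most
\[
t\log\bigl(2h(h+1)\bigr)+\sum_{i\leq t-h-1}\log\frac{N_i}{N_{i+h+1}}
\leq t\log\bigl(2h(h+1)\bigr)+(h+1)\log n=O(\log n).
\]
There are at most $h$ other terms, each at most $\log n$.
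\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
The process is efficient by Section~\ref{sub:process} and
Lemma~\ref{lem:charge}. Each node is eventually deleted or retired. Each
piece of a round has at most $L$ of its nodes retired during that round.
If a node is the $j$-th one retired from a piece of round $i$, give it
rank $(i-1)L+j$. The largest rank is $O(\log n)$.

By Property~3, distinct pieces of the same round are nonadjacent. Let
$H$ be a nonempty connected subgraph of $G-D_1$, and let $i$ be the
first round in which a node of $H$ is retired. At the beginning of round
$i$, all nodes of $H$ lie in pieces, and hence in the same piece. Those
retired in round $i$ have distinct ranks, and all others have larger
ranks. Thus $H$ has a unique node of smallest rank.
\end{proof}

\section{Task 3: obtaining constant treewidth}
\label{sec:task3}

\begin{lemma}
\label{lem:width}
Given a node set $W$ and an $O(\log n)$-ranking of $G[W]$, there is an
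efficient process, starting from the piece $W$, that deletes a set $D_2$
with $\tw(G[W\setminus D_2])\leq 16h+11$.
\end{lemma}

\begin{proof}
The process is recursive. A call receives a nonempty piece $U$ with
$G[U]$ connected, together with a \emph{border} $X$. The border is a set
of fewer than $k$ retired nodes that contains every undeleted node of
$W\setminus U$ adjacent to $U$. We start with one call for each
component of $G[W]$, with an empty border.

A call on $(U,X)$ first retires the node $u$ of smallest rank in $U$.
Let $U'=U\setminus\{u\}$ and $X'=X\cup\{u\}$. The call then creates a
\emph{bag} and its recursive calls as follows.
\begin{itemize}
\item \emph{Case 1: $|X'|<k$.} The bag is $X'$. Recurse on each
component of $G[U']$ with border $X'$.
\item \emph{Case 2: $|X'|=k$.} Apply Lemma~\ref{lem:flow} to
$U'\cup X'$, with the nodes of $X'$ as single-node trees. Sweep $U'$ at
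rate one, using the restriction of the resulting sweep. Let $M$ be the
set of middle nodes of $U'\cup X'$ at the drawn threshold. The bag is
$X'\cup M$. Recurse on each component induced by the low nodes of $U'$,
with the border formed by $M$ and the low nodes of $X'$. Treat the high
nodes symmetrically.
\end{itemize}
In Case~2, Lemma~\ref{lem:flow}(1) and Property~2 show that each new
border has at most $h+k-(4h+4)<k$ nodes. It contains all the required
neighbors, because no low node is adjacent to a high node and no node of
$X'$ is cut. Thus all recursive calls are valid.

We show by induction that the bags of the call on $(U,X)$ and of its
descendants form a tree decomposition of $G[(U\cup X)\setminus D_2]$
whose root bag contains $X$. Each undeleted node of $U\cup X$ lies
either in the bag of the call or in the piece of exactly one child. An
edge between undeleted nodes either lies within the bag, or has one end
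in the piece of a child and the other in that child's piece or border.
The border of each child is contained in the bags of both the child and
the parent. Joining the bag of the call to the root bags of its children
therefore gives the required tree decomposition. Each bag has at most
$k+h=16h+12$ nodes, which proves the bound on the treewidth.

Each call retires a node, so the running time is polynomial. The
smallest rank in a piece strictly increases from a call to its children.
Hence each node lies in the pieces of $O(\log n)$ calls, each of which
charges it at most five. The process is efficient.
\end{proof}

We can now prove the main lemma, and with it
Theorems~\ref{thm:cycle} and~\ref{thm:general}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $D_0$ be the set of heavy nodes. By $w(S)\leq 2$, we have
$|S\cap D_0|\leq 32(h+1)/\rho$. The graph $G-D_0$ is $h$-thin and has no
heavy nodes. Apply Lemma~\ref{lem:rank} to it to obtain $D_1$ and a
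ranking. Then apply Lemma~\ref{lem:width} to
$W=V(G)\setminus(D_0\cup D_1)$ to obtain $D_2$. Output
$D=D_0\cup D_1\cup D_2$. We have $\tw(G-D)\leq 16h+11$.

Lemma~\ref{lem:survive} applies to the first process and, conditioned on
any outcome of the first, to the second. Hence, with probability
$n^{-O(1)}$,
\[
|S\cap D|\leq\frac{32(h+1)}{\rho}+\frac{1024}{\rho^2}.
\]
The lemma follows for a sufficiently large constant $c$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclude}

We have shown that a shortest cycle of length divisible by a fixed
integer $q$ can be found in randomized polynomial time. The same holds
when each edge carries a label in $\{1,\ldots,q\}$ and the sum of the
labels must be divisible by $q$: replace an edge with label $j$ by a
path of $j$ edges of the same total weight.

Three questions remain. First, our algorithm always returns a feasible
subgraph if it returns one, but optimality holds only with high
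probability, and we do not know how to derandomize it. Second, the
exponent of its running time grows rapidly with $h$. In the generality
of Theorem~\ref{thm:general}, some dependence on the family is to be
expected, since finding $p$ disjoint cycles of minimum total weight is
W[1]-hard in $p$~\cite{Bentert}. The $q$-girth itself might still be
fixed-parameter tractable in $q$. Third, the cycles whose length has a
prescribed nonzero residue modulo $q$ do not form an unavoidable family,
as $q$-divisible subdivisions of large grids show. Our method does not
find a shortest cycle of that kind.

\end{document}
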